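\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{setup}[thm]{Setup}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\volK}{\operatorname{vol}_{\mathrm{Kob}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}

\title{Uniformization of klt pairs by their Kobayashi indicatrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

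\begin{abstract}
Let $(X,\Delta)$ be a projective klt pair with standard coefficients and ample log canonical divisor. We prove that $(K_X+\Delta)^n$ is at least the volume of the Kobayashi metric, and that equality holds exactly when the pair is uniformized by a bounded symmetric domain. Equality of the two volume forms at a single point already suffices, and the domain is then the Kobayashi indicatrix at that point. No reduction of the structure group is assumed. In particular, the pair is a ball quotient if and only if the Schwarz lemma of the ball holds for its K\"ahler--Einstein metric at one point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Among varieties with ample canonical class, ball quotients are those for which the Miyaoka--Yau inequality is an equality. This article shows that the quotients of \emph{all} bounded symmetric domains, singular ones included, form the equality case of a single inequality. It compares the canonical volume with a volume built from holomorphic discs.

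Previous uniformization criteria are due to:
\begin{itemize}
\item Aubin and Yau \cite{Aub78,Yau78}, for manifolds and the ball,
\item Simpson \cite{Sim88}, for manifolds and arbitrary bounded symmetric domains,
\item Greb, Kebekus, Peternell and Taji \cite{GKPT20} and Claudon, Graf and Guenancia \cite{CGG24}, for klt varieties and klt pairs and the ball,
\item Patel \cite{Pat23} and Graf and Patel \cite{GP24}, for klt varieties and klt pairs and arbitrary domains, and
\item Catanese and Franciosi \cite{CF26}, for orbifold quotients of domains without ball factors.
\end{itemize}
For domains other than the ball, these criteria start from a reduction of the structure group of the tangent bundle, or from a tensor defining one. Here that reduction is part of the conclusion. We work in the setting of \cite{GP24}.

\begin{setup}\label{std}
Let $\cX=(X,\Delta)$ be a complex projective klt pair of dimension $n\ge2$, with $\Delta=\sum(1-\frac1{m_i})\Delta_i$ for integers $m_i\ge2$ and with $K_X+\Delta$ ample. We write $\cX^\circ=(X^\circ,\Delta^\circ)$ for its orbifold locus, $X^*=X_{\mathrm{reg}}\setminus\supp\Delta$, and $\omega\in c_1(K_X+\Delta)$ for its K\"ahler--Einstein metric.
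\end{setup}

A \emph{disc centred at} $x\in X^*$ is a holomorphic map $f\colon\D\to X$ from the unit disc with $f(0)=x$ that lifts to an orbifold chart near every point of $f^{-1}(X^\circ)$. The \emph{Kobayashi indicatrix} is
\[
I_x=\{\,tf'(0)\mid 0\le t<1,\ f\text{ a disc centred at }x\,\}\subset T_xX .
\]
Let $B_x$ be its convex hull. Every bounded pseudoconvex domain $\Omega\subset T_xX$ has a complete K\"ahler--Einstein metric $\omega_\Omega$, normalized like $\omega$. We define a volume element on $T_xX$ by $\kappa_x=\omega_{B_x}^n(0)$ if $B_x$ is bounded, and by $\kappa_x=0$ otherwise. The \emph{Kobayashi volume} is
\[
\volK(\cX)=\int_{X^*}\kappa .
\]
We use the lower integral, so measurability plays no role.

\begin{thm}[Uniformization by the indicatrix]\label{main}
Let $\cX$ be as in Setup~\ref{std}. Then $\kappa\le\omega^n$ on $X^*$, and hence
\[
\volK(\cX)\le(K_X+\Delta)^n .
\]
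Moreover, the following conditions are equivalent.
\begin{enumerate}
\item $\cX$ is uniformized by a bounded symmetric domain.
\item $\volK(\cX)=(K_X+\Delta)^n$.
\item $\kappa_x=\omega^n(x)$ for one point $x\in X^*$.
\end{enumerate}
If they hold, the domain is $I_x=B_x$, for any $x\in X^*$.
\end{thm}

In particular, equality at one smooth point forces all singularities of the pair to be quotient singularities.

The closest earlier result is due to Zhang \cite[Theorem~B]{Zha26}, who builds on OpenAI's proof of Kobayashi's ampleness conjecture \cite{OAI26}. He proves the volume inequality on compact K\"ahler manifolds, and observes that it is an equality on smooth compact quotients of bounded symmetric domains. He also points out the difficulty of running the argument on singular canonical models. What we add is the converse, that is, the implications (2)~$\Rightarrow$~(1) and (3)~$\Rightarrow$~(1), which are new already for manifolds, together with the inequality for klt pairs.

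\subsection*{Outline of proof}

Call a bounded pseudoconvex domain $\Omega\subset T_xX$ \emph{admissible} if it contains $I_x$ and satisfies $\lambda\overline\Omega\subset\Omega$ for all $\lambda\in\D$. For instance, $B_x$ is admissible if it is bounded. Choose coordinates on a ball $U\Subset X^*$ centred at $x$, and use the induced linear coordinates on $T_xX$. Put
\[
\phi=\log\det\omega\quad\text{on }U,\qquad u=\log\det\omega_\Omega\quad\text{on }\Omega .
\]
We write $\mean{\,\cdot\,}$ for the mean over the unit circle. The first half of the proof is the following estimate.

\begin{thm}[Disc inequality]\label{disc}
If $\Omega$ is admissible, then every holomorphic map $f\colon\overline\D\to U$ with $f(0)=x$ satisfies
\[
\mean{\phi\circ f}\ge u(f'(0)).
\]
In particular, $\omega^n(x)\ge\omega_\Omega^n(0)$.
\end{thm}

For smooth $X$ and $\Delta=0$, this is contained in \cite{Zha26}. In general, we pass to an orbifold compactification of $\cX^\circ$. There we approximate $\omega^n$ by volume forms of Hermitian metrics with Chern scalar curvature at least $-n$. For these metrics we take the second variation of an extremal disc along a frame that is unitary on the boundary, as in \cite{DGX26,OAI26}. In the K\"ahler case, Iwai \cite{Iwa26} noticed that this method needs only a scalar curvature bound. To prevent bubbling we use the Green energy introduced for this purpose by Li, Sun, Wang and Zhou \cite{LSWZ26}.

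The second half treats the case of equality.

\begin{thm}[Rigidity at one point]\label{rigid}
If $\Omega$ is admissible and $\omega^n(x)=\omega_\Omega^n(0)$, then $\Omega$ is a bounded symmetric domain and $\cX$ is uniformized by $\Omega$.
\end{thm}

For small $v\in T_xX$, we minimize $\mean{\phi\circ f}$ among small discs with $f'(0)=v$. As a function of $v$, the minimum is a supersolution of the K\"ahler--Einstein equation. It touches $u$ from above, so the two agree. This forces the minimizers $f_v$ to depend holomorphically on $v$, and $v\mapsto f_v(1)$ to be an isometry. The last map is reminiscent of Lempert's circular representation of a convex domain \cite{Lem81}. The singularities are finally handled by the theorem of Graf and Patel.

\subsection*{Applications: converses to the Schwarz lemma}

Each bounded symmetric domain, including the reducible and the exceptional ones, is recognized by its own Schwarz lemma.

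\begin{cor}[Quotients of a given domain]\label{given}
Let $\cX$ be as in Setup~\ref{std}, and let $\cD\subset\C^n$ be a bounded symmetric domain in its Harish-Chandra realization. Then $\cX$ is uniformized by $\cD$ if and only if, for some $x\in X^*$, there is a complex linear isometry $(T_xX,\omega(x))\to(\C^n,\omega_\cD(0))$ that maps $I_x$ into $\cD$.
\end{cor}

We normalize lengths so that $|v|_\omega^2=(n+1)|v|^2$ at the centre of the unit ball.

\begin{cor}[Ball quotients]\label{ball}
Let $\cX$ be as in Setup~\ref{std}. If $\cX$ is not uniformized by the ball, then every $x\in X^*$ is the centre of a disc with $|f'(0)|_\omega^2>n+1$. If $\cX$ is uniformized by the ball, there is no such disc.
\end{cor}

There is also a version that does not mention the K\"ahler--Einstein metric. For a projective manifold $X$ with Kobayashi--Royden metric $k$, let $\ell(X)\in[0,\infty]$ be the infimum of the numbers $\ell>0$ such that some smooth closed real $(1,1)$-form $\rho\in c_1(K_X)$ satisfies $\rho\le\ell k^2$.

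\begin{cor}[Length of the canonical class]\label{length}
Let $X$ be a projective manifold of dimension $n\ge2$ with $K_X$ ample. Then $\ell(X)\ge n+1$, with equality if and only if $X$ is a ball quotient.
\end{cor}

\begin{rem}
Corollaries~\ref{ball} and~\ref{length} are hyperbolic counterparts of the characterization of $\mathbb P^n$ by rational curves of anticanonical degree $n+1$ \cite{CMS02,Keb02}. The inequality in Corollary~\ref{length} also follows from \cite{Zha26}.
\end{rem}

\section{Preliminaries on orbifolds and discs}

For the orbifold language we follow \cite[Section~2]{GP24}. All orbifolds have trivial generic stabilizer. We put $dd^c=\frac i{2\pi}\partial\bar\partial$, and identify $\alpha=\frac i{2\pi}\sum a_{j\bar k}\,dw_j\wedge d\bar w_k$ with the Hermitian form $\alpha(v)=\sum a_{j\bar k}v_j\bar v_k$. In coordinates, a volume form is identified with its density, the density of $\alpha^n$ being $\det\alpha$.

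\subsection{K\"ahler--Einstein metrics and uniformization}

By \cite{CY80,MY83}, a bounded pseudoconvex domain $\Omega\subset\C^n$ has a unique complete K\"ahler metric $\omega_\Omega=dd^cu$ with $\det(u_{j\bar k})=e^u$. It is invariant under $\Aut(\Omega)$.

By \cite{EGZ09}, the metric $\omega$ of Setup~\ref{std} exists, is unique, and has the following properties. It is smooth on $X^*$, where $dd^c\log\det\omega=\omega$. Its total volume is $(K_X+\Delta)^n$. If $s$ is a local generator of $\mathcal O_X(m(K_X+\Delta))$, then $\log(|s|^{2/m}/\omega^n)$ is locally bounded on $X$. Both $\omega|_{X^*}$ and $\omega_\Omega$ are real analytic, by elliptic regularity.

By \cite[Theorem~6.2]{GuP16}, $\omega$ has cone singularities along $\Delta$ on the log smooth locus. Thus in an orbifold chart at a general point of $\Delta_i$, it is bounded above and below by positive multiples of the Euclidean metric.

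We will use the following part of the main result of Graf and Patel.

\begin{thm}[{\cite[Theorem~1.2]{GP24}}]\label{GP}
Let $\cD=G_0/K_0$ be a bounded symmetric domain. Let $K$ be the complexification of $K_0$, and let $\mathfrak g=\mathfrak g^{-1,1}\oplus\mathfrak g^{0,0}\oplus\mathfrak g^{1,-1}$ be the complexified Lie algebra of $G_0$. Suppose that $\cX^\circ$ carries an orbi-principal $K$-bundle $P$ with
\[
T_{\cX^\circ}\cong P\times_K\mathfrak g^{-1,1},\qquad
\tilde c_2(P\times_K\mathfrak g)\cdot(K_X+\Delta)^{n-2}=0 .
\]
Then $\cX$ is uniformized by $\cD$.
\end{thm}

\subsection{Compactifying the orbifold locus}

\begin{lem}\label{model}
There is a compact K\"ahler orbifold $\cY$ with a morphism $\cY\to X$ such that the preimage of $X^\circ$ is dense and equal to $\cX^\circ$, and such that sections of $m(K_X+\Delta)$, for sufficiently divisible $m$, pull back to holomorphic pluricanonical forms on $\cY$.
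\end{lem}

\begin{proof}
The smooth Deligne--Mumford stack $\cX^\circ$ has a quasi-projective coarse space. By \cite[Theorems~4.4 and~5.3]{Kre09}, it is a locally closed substack of a proper Deligne--Mumford stack $\mathcal P$ with projective coarse space. Take its closure in $\mathcal P\times X$. Since $\cX^\circ\to X^\circ$ is proper, no points are added over $X^\circ$. Functorial resolution makes the closure smooth and the complement of $\cX^\circ$ a simple normal crossing divisor.

Let $\cY$ be the root stack of large order along each component of this divisor. It is K\"ahler because its coarse space is projective. Suppose that a component has ramification index $e$ over a divisor of discrepancy $a>-1$ with respect to $(X,\Delta)$. A section of $m(K_X+\Delta)$ vanishes along it to order at least $m(e(a+1)-1)$, which is nonnegative for large $e$.
\end{proof}

\subsection{Discs in orbifolds}

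Fix a K\"ahler form $\beta$ on $\cY$, a point $x\in X^*\subset\cY$, and coordinates at $x$. A \emph{disc in $\cY$} is a holomorphic map from $\D$ to the coarse space, with $f(0)=x$, that lifts locally to charts everywhere. It projects to a disc in $\cX$, so $f'(0)\in\overline{I_x}$. Two local lifts differ by a unique element of the local group. Hence lifts exist over simply connected open sets mapping into a single chart, and $f^*T_\cY$ is a holomorphic vector bundle. We put
\[
A(f)=\int_\D f^*\beta,\qquad f^{(r)}(z)=f(rz).
\]
There are constants $\hbar,C>0$ such that, for every round disc $D(a,r)\subset\D$,
\begin{equation}\label{mv}
\int_{D(a,r)}f^*\beta<\hbar\quad\Longrightarrow\quad
|f'(a)|_\beta^2\le\frac C{r^2}\int_{D(a,r)}f^*\beta .
\end{equation}
Indeed, the proof for manifolds \cite[Section~4.3]{MS12} uses only the local inequality $\partial_z\partial_{\bar z}|f'|^2\ge-C|f'|^4$.

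Call $f$ \emph{regular} if it extends continuously to $\overline\D$ and $|f'|_\beta\in L^3(\D)$. Its local lifts are then of class $W^{1,3}$ up to the boundary.

\begin{lem}\label{deform}
Let $f$ be regular. Then $f^*T_\cY$ has a holomorphic frame of class $W^{1,3}$ over $\overline\D$. Every holomorphic section $\xi$ of class $W^{1,3}$ with $\xi(0)=0$ equals $\partial_\tau f_\tau|_{\tau=0}$ for a family of regular discs with $f_0=f$, depending holomorphically on $\tau$ in $W^{1,3}$. For every smooth closed real $(1,1)$-form $\alpha$,
\begin{equation}\label{var}
\partial_\tau\partial_{\bar\tau}\big|_{\tau=0}\,f_\tau^*\alpha=dd^c\big(\alpha(\xi)\big)\quad\text{in }L^{3/2}(\D).
\end{equation}
\end{lem}

\begin{proof}
In a $W^{1,3}$ trivialization, the Dolbeault operator is $\bar\partial+a$ with $a\in L^3$. Extending $a$ by zero defines a holomorphic bundle on $\C$. This bundle is trivial, which gives the frame.

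The frame bundle $M$ of $T_\cY$ is a complex manifold, and our frame is a $W^{1,3}$ lift $\tilde f\colon\overline\D\to M$. Lift $\xi$ to $\tilde f^*T_M$ by a connection. The vertical tangent bundle is trivial, so a Cauchy transform corrects this lift to a holomorphic one of class $W^{1,3}$ vanishing at $0$.

By \cite[Theorem~1.1]{For07}, the holomorphic $W^{1,3}$ maps $\D\to M$ form a complex Banach manifold, whose tangent vectors are the holomorphic $W^{1,3}$ sections. Evaluation at $0$ is a submersion. A holomorphic curve in its fibre, projected to $\cY$, gives the family. Formula \eqref{var} follows by writing $\alpha$ in terms of local potentials and commuting derivatives.
\end{proof}

If $\nabla$ and $R$ are the connection and curvature of $\beta$, and $\lambda$ is Lebesgue measure, a holomorphic section $\xi$ satisfies
\begin{equation}\label{bochner}
dd^c\big(\beta(\xi)\big)=\tfrac1\pi\big(|\nabla_z\xi|_\beta^2-R(f',\bar f',\xi,\bar\xi)\big)\,d\lambda .
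\end{equation}
For a Hermitian metric $g$ on $\cY$ and a disc of finite area, put
\[
\rho_g=dd^c\log\det g,\qquad
E_g(f)=\log\det g(x)+\int_\D\log\frac1{|z|^2}\,f^*\rho_g .
\]

\begin{lem}\label{frame}
There is a constant $C_0$, depending only on $g$ and $\beta$, such that for every regular disc $f$ there are holomorphic sections $e_1,\dots,e_n$ of $f^*T_\cY$, of class $W^{1,2}$, with the following properties.
\begin{enumerate}
\item They are $g$-orthonormal almost everywhere on $\partial\D$.
\item $|\det(e_1(0),\dots,e_n(0))|^2=e^{-E_g(f)}$.
\item $\sum_j\int_\D dd^c\big(\beta(ze_j)\big)\le C_0(1+A(f))$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\frac12\le r<1$. Matrix spectral factorization \cite{WM57}, in its smooth form \cite{Lem81}, gives a holomorphic frame $e^r$ on $\D_r=\{|z|<r\}$ that is smooth up to the boundary and $g$-orthonormal there. Let $H$ be its Gram matrix. Since $dd^c\log\det H=f^*\rho_g$, Jensen's formula gives
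\begin{equation}\label{detr}
|\det e^r(0)|^2=e^{-E_g(f^{(r)})}.
\end{equation}

Below, $C$ depends only on $g$ and $\beta$. The curvature of $g$ is bounded. So there is $b>0$ such that $dd^c\log g(s)\ge-bf^*\beta$ for all nonzero holomorphic sections $s$. Solve $dd^c\psi=bf^*\beta$ on $\D_r$ with zero boundary values. For $\zeta\in\C^n\setminus0$, the function $\log g(\sum\zeta_je^r_j)+\psi$ is subharmonic and constant on the boundary. Its outer normal derivative is therefore nonnegative. Thus the matrix $\partial_\nu H+(\partial_\nu\psi)\mathrm{Id}$ is positive semidefinite. Its trace is $\partial_\nu(\log\det H+n\psi)$, whose integral is at most $CA(f)$ by Stokes' theorem. Also $\partial_\nu\psi\ge0$ has integral at most $CA(f)$. Hence
\[
\int_{|z|=r}\|\partial_\nu H\|\,|dz|\le CA(f).
\]

Write $\beta=g(B\,\cdot,\cdot)$, and let $\nabla^g$ be the Chern connection of $g$. On the boundary,
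\[
\partial_z\sum_j\beta(e^r_j)=\partial_z(\tr B\circ f)+\sum_jg(B\nabla^g_ze^r_j,e^r_j).
\]
The last sum is bounded by $C\|\partial_\nu H\|$, because $g(\nabla^g_ze^r_j,e^r_k)=\partial_zH_{jk}$ and $H$ is constant along the boundary. Since $dd^c\tr B\le C\beta$, Stokes' theorem gives $\sum_j\int_{\D_r}dd^c(\beta(e^r_j))\le CA(f)$. The boundary values of $\sum\beta(e^r_j)$ are bounded by $\max\tr B$, so
\begin{equation}\label{fluxr}
\sum_j\int_{\D_r}dd^c\big(\beta(ze^r_j)\big)\le C_0(1+A(f)).
\end{equation}

Now express $e^r$ as a matrix in the frame of Lemma~\ref{deform}. These matrices are bounded uniformly in $r$, by the maximum principle. By \eqref{bochner} and \eqref{fluxr}, the matrices $e^r(rz)$ are bounded in $W^{1,2}(\D)$. Along a sequence $r\to1$, they converge locally uniformly and weakly to a matrix $e$, and their boundary values converge in $L^2$. This gives (1), and \eqref{detr} gives (2). Finally, (3) follows from \eqref{fluxr}, using Fatou's lemma for the first term of \eqref{bochner} and dominated convergence for the second.
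\end{proof}

\section{Proof of Theorem~\ref{disc}}

We first prove a disc inequality for smooth Hermitian metrics on $\cY$. We then produce enough such metrics to recover $\omega^n$, and pass to the limit.

\subsection*{Step I: extremal discs}

\begin{prp}\label{core}
Suppose that $I_x$ is bounded. Let $h$ be smooth and strictly plurisubharmonic near $\overline{I_x}$, with $\det(h_{j\bar k})=e^h$. Let $g$ be a Hermitian metric on $\cY$ with $\tr_g\rho_g\le n$. Then $E_g(f)\ge h(f'(0))$ for every disc $f$ of finite area in $\cY$.
\end{prp}

\begin{proof}
Put $Q(f)=E_g(f)-h(f'(0))$. By Lemma~\ref{model}, there is an $m$-canonical form $s$ on $\cY$ with $s(x)\ne0$. The function $\log|s|_g^{2/m}$ is bounded above and satisfies $dd^c\log|s|_g^{2/m}\ge-\rho_g$. By Jensen's formula, $E_g$ is bounded below, and hence so is $Q$.

Suppose that $Q(f_*)<-c$ for some disc $f_*$ and some $c>0$. After a dilation, $f_*$ extends past $\overline\D$. For any disc $f$, put
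\[
\psi_f(z)=\int_\D\log\Big|\frac{z-w}{1-\bar wz}\Big|^2f^*\beta(w),\qquad
N(f)=-\int_\D\psi_f\,f^*\beta\in[0,\infty],
\]
and consider
\[
J=Q+\eps\log(1+A)+\delta N .
\]
First choose $\eps>0$ with $\eps C_0<c/2$ and $Q(f_*)+\eps\log(1+A(f_*))<-c$. All discs with $J<0$ then satisfy $A\le A_0$, where $A_0$ does not depend on $\delta$. Put $C_1=\max\tr_g\beta$. Now choose $\delta>0$ with $J(f_*)<-c$ and $2\delta C_1A_0<c/2$.

\emph{A minimizer exists.} Along a minimizing sequence, $A$ and $N$ are bounded. The kernel defining $N$ tends to $+\infty$ on the diagonal. So the areas of the restrictions to $D(a,r)$ tend to zero with $r$, uniformly along the sequence and locally uniformly in $a$. By \eqref{mv}, a subsequence converges locally uniformly, together with its local lifts, to a disc $f$. The functionals $A$ and $N$ are lower semicontinuous by Fatou's lemma. The values of $Q$ converge, because the areas are bounded and $\log|z|$ vanishes on $\partial\D$. Thus $f$ minimizes $J$, and $Q(f)<-c$.

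\emph{The minimizer is regular.} For $\frac12\le r<1$ we have $|Q(f^{(r)})-Q(f)|\le C(1-r)$. Also $N(f^{(r)})\le N(f)$, by domain monotonicity of the Green function. Minimality gives
\[
\int_{r<|z|<1}f^*\beta\le C(1-r).
\]
By \eqref{mv}, $|f'(z)|_\beta\le C(1-|z|)^{-1/2}$, so $f$ extends continuously to $\overline\D$. The integral of $|f'|_\beta^3$ over the $k$-th dyadic annulus is $O(2^{-k/2})$. Hence $f$ is regular.

\emph{The second variation.} Let $\xi$ and $f_\tau$ be as in Lemma~\ref{deform}, and take all derivatives at $\tau=0$. By \eqref{var} and Jensen's formula,
\[
\partial_\tau\partial_{\bar\tau}E_g=\mean{\rho_g(\xi)},\qquad
\partial_\tau\partial_{\bar\tau}A=\int_\D dd^c\big(\beta(\xi)\big).
\]
Let $\mathcal H[\beta(\xi)]$ be the harmonic function with the boundary values of $\beta(\xi)$. Put $\dot\psi=\partial_\tau\psi_{f_\tau}\in W^{1,2}_0(\D)$. Since $N$ is a continuous quadratic form in $f^*\beta\in L^{3/2}$, we get
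\[
\partial_\tau\partial_{\bar\tau}N
=2\int_\D\big(\mathcal H[\beta(\xi)]-\beta(\xi)\big)f^*\beta+\frac2\pi\int_\D|\dot\psi_{\bar z}|^2d\lambda .
\]
As $\beta$ is K\"ahler, $\dot\psi_{z\bar z}=\partial_z\,\beta(\xi,f')$. So $\dot\psi_{\bar z}-\beta(\xi,f')$ is antiholomorphic, and therefore orthogonal to $\dot\psi_{\bar z}$ in $L^2$. It follows that
\[
\frac1\pi\int_\D|\dot\psi_{\bar z}|^2d\lambda\le\frac1\pi\int_\D|\beta(\xi,f')|^2d\lambda\le\int_\D\beta(\xi)\,f^*\beta .
\]
Let $L$ be the Levi form of $h$ at $f'(0)$. From $\partial_\tau\partial_{\bar\tau}J\ge0$ and the concavity of the logarithm we obtain
\begin{equation}\label{second}
L(\xi'(0))\le\mean{\rho_g(\xi)}+\frac{\eps}{1+A(f)}\int_\D dd^c\big(\beta(\xi)\big)+2\delta\int_\D\mathcal H[\beta(\xi)]\,f^*\beta .
\end{equation}

Every term is continuous for the $W^{1,2}$ norm on holomorphic sections. This follows from \eqref{bochner}, from $|f'|^2\in L^{3/2}$, and from the embeddings of $W^{1,2}(\D)$ into $L^6(\D)$ and $L^6(\partial\D)$. By polynomial approximation in the frame of Lemma~\ref{deform}, inequality \eqref{second} therefore holds for the sections $\xi=ze_j$ given by Lemma~\ref{frame}. Summing over $j$ gives
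\[
\sum_jL(e_j(0))\le n+\eps C_0+2\delta C_1A_0<n+c .
\]
On the other hand, the matrix of $L$ in the basis $e_j(0)$ has determinant $e^{-Q(f)}>e^c$. Its trace is thus at least $ne^{c/n}>n+c$, a contradiction.
\end{proof}

\subsection*{Step II: approximating the K\"ahler--Einstein volume form}

\begin{prp}\label{approx}
For every compact set $Z\subset X^*$ and every $\eps>0$, there is a Hermitian metric $g$ on $\cY$ with $\tr_g\rho_g\le n$ everywhere and $g^n\le e^\eps\omega^n$ on $Z$.
\end{prp}

\begin{proof}
We use Perron's method. Put $\det_+\alpha=\det\alpha$ if $\alpha\ge0$, and $\det_+\alpha=0$ otherwise. This function is continuous and increasing in $\alpha$. Call a smooth positive volume form with local densities $e^\varphi$ a \emph{strict supersolution} if $\det_+dd^c\varphi<e^\varphi$. Let $\cS$ be the set of strict supersolutions on $\cY$. It contains all large multiples of any volume form.

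\emph{Every $V\in\cS$ is the volume form of a metric with $\tr_g\rho_g<n$.} Let $\rho=dd^c\log V$. At each point there is a positive Hermitian form $\gamma$ on the cotangent space with $\det\gamma>1/V$ and $\tr(\gamma\rho)<n$. Both conditions are open and convex in $\gamma$. Averaging over the local groups and using a partition of unity gives a smooth global such $\gamma$. Scale it down so that $\det\gamma=1/V$, and let $g$ be its dual.

\emph{Regularized minima.} Let $e^{\varphi_1}$ and $e^{\varphi_2}$ be strict supersolutions on an open set, and put $w=\varphi_1-\varphi_2$. Suppose that $\{|w|\le\eta_0\}$ is compact for some $\eta_0>0$. After subtracting an arbitrarily small constant from $\varphi_1$, we may assume that $0$ is a regular value of $w$. Choose a smooth concave function $\chi$ with $\chi(t)=\min(t,0)$ for $|t|\ge1$ and $\chi''<0$ on $(-1,1)$. Set $\varphi=\varphi_2+\eta\chi(w/\eta)$. Then $\varphi\le\min(\varphi_1,\varphi_2)$, with equality where $|w|\ge\eta$, and
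\[
dd^c\varphi=\chi'\,dd^c\varphi_1+(1-\chi')\,dd^c\varphi_2+\eta^{-1}\chi''\,dw\wedge d^cw .
\]
Fix a small $\sigma>0$. Where $\chi'\le\sigma$ or $\chi'\ge1-\sigma$, the strict inequality for $\varphi_2$ or $\varphi_1$ persists for $\varphi$, provided that $\eta$ is small. Elsewhere $\chi''$ is bounded away from zero, so $dd^c\varphi$ has a negative eigenvalue for small $\eta$. Thus $e^\varphi$ is a strict supersolution.

In particular, any two elements of $\cS$ have a common lower bound in $\cS$. Let $V_*=\inf\cS$, which is upper semicontinuous. A finite covering argument now shows:
\begin{equation}\label{dini}
\parbox{0.85\textwidth}{if $W$ is continuous and $V_*<W$ on a compact set, then some $V\in\cS$ satisfies $V<W$ on that set.}
\end{equation}
So it remains to prove $V_*\le\omega^n$ on $X^*$. We may assume that $V_*$ is not identically zero there.

\emph{The infimum is a subsolution.} Let $q$ be a smooth function touching $\log V_*$ from above at $y\in X^*$. We claim that
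\begin{equation}\label{sub}
\textstyle\det_+dd^cq(y)\ge V_*(y).
\end{equation}
Suppose not. Add to $q$ a small multiple of the squared distance from $y$, and subtract a still smaller constant. Then $e^q$ is a strict supersolution on a small closed ball, with $e^q>V_*$ on the boundary and $e^{q(y)}<V_*(y)$. By \eqref{dini}, some $V\in\cS$ is smaller than $e^q$ on the boundary. The regularized minimum of $e^q$ and $V$ extends by $V$ to an element of $\cS$. It is smaller than $V_*$ at $y$, which is absurd.

\emph{Comparison with $\omega^n$.} By \eqref{sub}, every smooth function touching $\log V_*$ from above has a semipositive Levi form at the point of contact. So $\log V_*$ is plurisubharmonic on $X^*$ \cite[Proposition~1.3]{EGZ11}. Let $s$ be a local generator of $\mathcal O_X(m(K_X+\Delta))$. The plurisubharmonic function $\log(V_*/|s|^{2/m})$ is bounded above near points of $X^\circ$, because $|s|^{2/m}$ is a smooth positive volume form in the orbifold charts. By the extension theorems on normal spaces \cite{GR56}, it extends first over $X^\circ$, and then over $X\setminus X^\circ$, which has codimension at least two. Consequently $V_*/\omega^n$ is bounded above on $X^*$.

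Fix $y\in X^*$ with $V_*(y)>0$. By ampleness, there is a global section $s$ of some $\mathcal O_X(m(K_X+\Delta))$ that vanishes on $X\setminus X^*$ but not at $y$. Scale it so that $|s|^{2/m}\le\omega^n$. For $0<t<1$, the upper semicontinuous function
\[
w_t=(1-t)\log\frac{V_*}{\omega^n}+t\log\frac{|s|^{2/m}}{\omega^n}
\]
tends to $-\infty$ along $\{s=0\}$, so it attains its maximum outside this set. At a maximum point, $\log V_*$ is touched from above by a function $q$ with $dd^cq=\omega/(1-t)$. By \eqref{sub}, $V_*\le(1-t)^{-n}\omega^n$ there. Hence $w_t(y)\le-n(1-t)\log(1-t)$. Letting $t\to0$ gives $V_*(y)\le\omega^n(y)$.
\end{proof}

\subsection*{Step III: conclusion}

Let $f$ be as in Theorem~\ref{disc}. For $0<t<1$, the function $h(v)=u(tv)+2n\log t$ is defined on $t^{-1}\Omega\supset\overline{I_x}$ and satisfies $\det(h_{j\bar k})=e^h$. Choose $g$ by Proposition~\ref{approx} with $Z=f(\overline\D)$. Jensen's formula and Proposition~\ref{core} give
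\[
\mean{\phi\circ f}+\eps\ge\mean{\log\det g\circ f}=E_g(f)\ge u(tf'(0))+2n\log t .
\]
Let $\eps\to0$ and $t\to1$. The last assertion of the theorem is the case of the constant disc. \qed

\section{Proof of Theorem~\ref{rigid} and of the main result}

There are again three steps. We construct a local isometry between $\Omega$ and $X$, deduce that $\Omega$ is symmetric, and extend the resulting structure over the orbifold locus.

\subsection*{Step I: a local isometry}

Choose coordinates $w$ at $x$ in which $\omega(x)$ is the identity matrix. Then $\phi=2\operatorname{Re}q+|w|^2+O(|w|^3)$ for a holomorphic polynomial $q$ with $q(0)=0$. Replacing $w_1$ by $\int_0^{w_1}e^q\,dw_1$ is a change of coordinates with Jacobian $e^q$. We may therefore assume that
\[
\phi(w)=|w|^2+O(|w|^3),
\]
and that the real Hessian $D^2\phi$ is uniformly positive definite on $U$. The hypothesis of the theorem reads $u(0)=0$.

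Let $\mathcal B$ be the Banach space of $C^{1/2}$ maps $\partial\D\to\C^n$ whose Fourier series involve only the powers $z^k$ with $k\ge2$. We extend such maps holomorphically to $\D$. The Fourier projection $\Pi\colon C^{1/2}\to\mathcal B$ is bounded. Consider the equation
\[
\Pi\Big(\frac{\partial\phi}{\partial\bar w}(vz+b)\Big)=0,\qquad v\in\C^n,\ b\in\mathcal B .
\]
Its left side is smooth in $(v,b)$, and its derivative in $b$ at $(0,0)$ is the identity. The implicit function theorem gives a smooth solution $b(v)$ for small $v$, with $b(0)=0$. Put
\[
f_v=vz+b(v),\qquad p(v)=\mean{\phi\circ f_v}.
\]
The equation says that $f_v$ is a critical point of $\mean{\phi\circ f}$ under variations in $\mathcal B$. Theorem~\ref{disc}, applied to the dilations of $f_v$, gives
\begin{equation}\label{touch}
p\ge u,\qquad p(0)=u(0).
\end{equation}

We now compute the Levi form of $p$. Fix $v$. The formula
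\[
\|\xi\|_v^2=\mean{D^2\phi(f_v)(\xi,\xi)}
\]
defines a real Hilbert norm on the Hardy space $H^2=H^2(\D,\C^n)$. For $a\in\C^n$, let $\dot f_a$ be the derivative of $f_v$ in the direction $a$. It is real linear in $a$, and $\dot f_a-az\in\mathcal B$. Differentiating the critical point equation shows that $\dot f_a$ is orthogonal to $\mathcal B$, and hence to its closure $z^2H^2$. The second derivatives of $f_v$ lie in $\mathcal B$, so criticality also gives $D^2p(a,a)=\|\dot f_a\|_v^2$. Therefore
\begin{equation}\label{pyth}
\|\xi\|_v^2=D^2p(a,a)+\|\xi-\dot f_a\|_v^2
\qquad\text{for }\xi\in zH^2\text{ with }\xi'(0)=a .
\end{equation}
Note also that $D^2p$ is positive definite.

By spectral factorization \cite{WM57}, there is a bounded holomorphic matrix $(e_1,\dots,e_n)$ on $\D$, with bounded inverse, whose columns are orthonormal for $\omega(f_v(z))$ at almost every $z\in\partial\D$. Put $a_j=e_j(0)$. The logarithm of the modulus of its determinant is bounded and harmonic, and $\log\det\omega=\phi$. Hence
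\[
|\det(a_1,\dots,a_n)|^2=e^{-p(v)} .
\]
Let $M$ be the matrix of the Levi form of $p$ at $v$ in the basis $a_1,\dots,a_n$. Recall that the Levi form on a vector $a$ is $\frac14(D^2(a,a)+D^2(ia,ia))$. Applying \eqref{pyth} to $ze_j$ and to $ize_j$ and summing, we find
\begin{equation}\label{defect}
\begin{split}
\tr M&=n-\tfrac14\sum_j\big(\|ze_j-\dot f_{a_j}\|_v^2+\|ize_j-\dot f_{ia_j}\|_v^2\big),\\
\det M&=e^{-p}\det(p_{j\bar k}).
\end{split}
\end{equation}
As $M$ is positive definite with trace at most $n$, we obtain $\det(p_{j\bar k})\le e^p$.

Since $\det(u_{j\bar k})=e^u$, the difference $d=p-u$ satisfies
\[
\sum c^{j\bar k}d_{j\bar k}=\log\det(p_{j\bar k})-\log\det(u_{j\bar k})\le d ,
\]
where $(c^{j\bar k})=\int_0^1(tp_{j\bar k}+(1-t)u_{j\bar k})^{-1}dt$ is positive definite. By \eqref{touch} and Hopf's strong maximum principle, $p=u$ near $0$.

Thus $\det M=1$ and $\tr M\le n$, which forces $M=\mathrm{Id}$. By \eqref{defect},
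\[
\dot f_{a_j}=ze_j,\qquad\dot f_{ia_j}=ize_j .
\]
So $\dot f_a$ is complex linear in $a$, at every small $v$, and $F(v)=f_v(1)$ is holomorphic. The basis $a_j$ is orthonormal for $\omega_\Omega(v)$, because $M=\mathrm{Id}$. The vectors $\dot f_{a_j}(z)$ are orthonormal for $\omega(f_v(z))$ almost everywhere on $\partial\D$, and hence everywhere by continuity. Taking $z=1$, we conclude that
\[
F(0)=x,\qquad F^*\omega=\omega_\Omega\quad\text{near }0 .
\]

\subsection*{Step II: the domain is symmetric}

A local isometry from a connected, simply connected analytic Riemannian manifold to a complete analytic one of the same dimension extends from any small ball to the whole source \cite[Ch.~VI, Theorem~6.3]{KN63}. Hence $F^{-1}$ extends to a holomorphic local isometry
\[
\operatorname{dev}\colon\widetilde{X^*}\to\Omega
\]
on the universal cover of $X^*$. The domain $\Omega$ is star-shaped, hence simply connected. By the same theorem, its local holomorphic isometries extend to automorphisms. So $\operatorname{dev}$ is equivariant for a holonomy representation $\pi_1(X^*)\to\Aut(\Omega)$.

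The domain $\Omega$ is bounded and circular, and contains $0$. By \cite{BKU78}, the orbit $O=\Aut(\Omega)\cdot0$ equals $\Omega\cap W$ for a complex linear subspace $W$. The function
\[
\theta(v)=\sup\{\,|h(v)|\mid h\colon\Omega\to\D\text{ holomorphic},\ h|_O=0\,\}
\]
is continuous, plurisubharmonic and invariant under $\Aut(\Omega)$. Thus $\theta\circ\operatorname{dev}$ descends to a bounded plurisubharmonic function on $X^*$. This function extends to the compact normal space $X$, so it is constant. Hence $\theta$ vanishes near $0$. But linear functions show that $\theta>0$ outside $W$. Therefore $W=T_xX$ and $\Omega$ is homogeneous. As $v\mapsto-v$ is a symmetry at $0$, it is a bounded symmetric domain.

\subsection*{Step III: extension over the orbifold locus}

Take an orbifold chart at a general point of $\Delta_i$. We may assume that it is a polydisc, that the ramification divisor is $\{z_1=0\}$, and that $\omega$ is comparable to the Euclidean metric. Let $\gamma\in\Aut(\Omega)$ be the holonomy around this divisor.

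By completeness of $\Omega$, the developing map has a limit $o\in\Omega$ along the segment $(t,0,\dots,0)$ as $t\to0$. The loops around the divisor become short, so $\gamma o=o$. By homogeneity we may assume $o=0$. Then $\gamma$ is linear by Cartan's theorem, and diagonalizable because it preserves $\omega_\Omega(0)$. The image of the developing map on this chart stays at bounded distance from $0$. So its differential, and the inverse of its differential, are bounded in the Euclidean norms.

In eigencoordinates, the components of the developing map are $z_1^{\alpha_j}h_j$, with $0\le\alpha_j<1$ and $h_j$ single-valued. They are bounded, so the $h_j$ extend holomorphically across $\{z_1=0\}$. Suppose that $\alpha_j>0$. Boundedness of the differential forces $z_1$ to divide $h_j$. But then $d(z_1^{\alpha_j}h_j)\to0$ along the divisor, which contradicts the bound on the inverse. So $\gamma=1$, and the developing map extends across the divisor as a local biholomorphism.

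Now let $U'$ be any orbifold chart of $\cX^\circ$ that is a ball. The local developing maps extend over the complement of an analytic subset of codimension at least two. This complement is simply connected, so they glue to a single map. By Hartogs' theorem it extends to $U'\to\overline\Omega$. Its Jacobian has no zeros in codimension one, and thus none at all. The map is therefore open, and takes values in the interior of $\overline\Omega$, which is $\Omega$.

We have obtained an atlas of $\cX^\circ$ with values in $\Omega$ and transition maps in $\Aut(\Omega)$. Its holonomy factors through $\pi_1(X,\Delta)$. After passing to a finite orbifold cover, which is again as in Setup~\ref{std}, we may assume that the holonomy lies in the identity component $G_0$. Write $\Omega=G_0/K_0$.

The homogeneous holomorphic bundle $G_0\times_{K_0}K$ induces an orbi-principal $K$-bundle $P$ on $\cX^\circ$ with $T_{\cX^\circ}\cong P\times_K\mathfrak g^{-1,1}$. On $\Omega$, the smooth bundle $G_0\times_{K_0}\mathfrak g$ is equivariantly isomorphic to $\Omega\times\mathfrak g$. So $P\times_K\mathfrak g$ has a flat connection. The number $\tilde c_2(P\times_K\mathfrak g)\cdot(K_X+\Delta)^{n-2}$ is computed by a Chern--Weil integral over a general complete intersection surface, which lies in $X^\circ$ \cite[Lemma~3.5]{CGG24}. It therefore vanishes. By Theorem~\ref{GP}, $\cX$ is uniformized by $\Omega$. \qed

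\subsection*{Proof of Theorem~\ref{main}}

The inequality $\kappa_x\le\omega^n(x)$ is trivial if $B_x$ is unbounded, and follows from Theorem~\ref{disc} otherwise. Integration gives the global inequality.

If (2) holds, some measurable minorant of $\kappa$ has the same integral as $\omega^n$. So $\kappa=\omega^n$ almost everywhere, and (3) follows. If (3) holds, then $B_x$ is bounded, and Theorem~\ref{rigid} gives (1).

Finally, assume (1) and let $x\in X^*$. Realize the domain $\cD$ as a balanced convex domain by the Harish-Chandra embedding. Choose the orbifold covering $q\colon\cD\to X$ with $q(0)=x$. It is unramified at $0$. The discs centred at $x$ are exactly the images of the holomorphic discs in $\cD$ centred at $0$. By the Schwarz lemma, $I_x=B_x=dq_0(\cD)$. By uniqueness of K\"ahler--Einstein metrics, $q^*\omega=\omega_\cD$. Hence $\kappa_x=\omega^n(x)$. This proves (2) and the last assertion. \qed

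\section{Converses to the Schwarz lemma}

\subsection*{Proof of Corollary~\ref{given}}

Given such an isometry, let $\Omega\subset T_xX$ be the preimage of $\cD$. It is admissible, and $\omega_\Omega(0)=\omega(x)$. Theorem~\ref{rigid} applies. Conversely, if $\cX$ is uniformized by $\cD$, take the inverse of $dq_0$ in the preceding proof. \qed

\subsection*{Proof of Corollary~\ref{ball}}

The K\"ahler--Einstein potential of the unit ball is
\[
u(v)=-(n+1)\log(1-|v|^2)+n\log(n+1).
\]
So for the ball, the condition of Corollary~\ref{given} at $x$ reads $I_x\subset\{|v|_\omega^2<n+1\}$. Equivalently, $|f'(0)|_\omega^2\le n+1$ for all discs centred at $x$. If this holds at one point, $\cX$ is uniformized by the ball. On a ball quotient it holds at every point, by the proof of Theorem~\ref{main}. \qed

\subsection*{Proof of Corollary~\ref{length}}

We may assume that $\ell=\ell(X)$ is finite. Choose forms
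\[
\rho_j=\omega+dd^c\psi_j\le\ell_jk^2,\qquad\ell_j\to\ell .
\]
At a minimum point $x_j$ of $\psi_j$, we have $\omega\le\rho_j\le\ell_jk^2$. Pass to a subsequence with $x_j\to x$. Since $k$ is upper semicontinuous on the tangent bundle \cite{Roy71}, we get $\omega\le\ell k^2$ on $T_xX$. Thus $\ell>0$, and the ball $\Omega=\{|v|_\omega^2<\ell\}$ is admissible. It satisfies
\[
\omega_\Omega^n(0)=\Big(\frac{n+1}{\ell}\Big)^n\omega^n(x).
\]
Theorem~\ref{disc} gives $\ell\ge n+1$. If equality holds, $X$ is a ball quotient by Theorem~\ref{rigid}. Conversely, on a ball quotient $\omega=(n+1)k^2$, so $\ell=n+1$. \qed

\begin{thebibliography}{LSWZ26}

\bibitem[Aub78]{Aub78} T.~Aubin, \emph{\'Equations du type Monge--Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. \textbf{102} (1978).

\bibitem[BKU78]{BKU78} R.~Braun, W.~Kaup and H.~Upmeier, \emph{On the automorphisms of circular and Reinhardt domains in complex Banach spaces}, Manuscripta Math. \textbf{25} (1978).

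\bibitem[CF26]{CF26} F.~Catanese and M.~Franciosi, \emph{Mok tensors and orbifold quotients of bounded symmetric domains without ball factors}, arXiv:2602.01980.

\bibitem[CY80]{CY80} S.-Y.~Cheng and S.-T.~Yau, \emph{On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. \textbf{33} (1980).

\bibitem[CMS02]{CMS02} K.~Cho, Y.~Miyaoka and N.~Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, Adv. Stud. Pure Math. \textbf{35} (2002).

\bibitem[CGG24]{CGG24} B.~Claudon, P.~Graf and H.~Guenancia, \emph{Equality in the Miyaoka--Yau inequality and uniformization of non-positively curved klt pairs}, C. R. Math. \textbf{362} (2024).

\bibitem[DGX26]{DGX26} Y.-H.~Du, B.~Guo and S.-Y.~Xie, \emph{Analytic construction of rational curves on Fano manifolds}, arXiv:2609.11612.

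\bibitem[EGZ09]{EGZ09} P.~Eyssidieux, V.~Guedj and A.~Zeriahi, \emph{Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. \textbf{22} (2009).

\bibitem[EGZ11]{EGZ11} P.~Eyssidieux, V.~Guedj and A.~Zeriahi, \emph{Viscosity solutions to degenerate complex Monge--Amp\`ere equations}, Comm. Pure Appl. Math. \textbf{64} (2011).

\bibitem[For07]{For07} F.~Forstneri\v c, \emph{Manifolds of holomorphic mappings from strongly pseudoconvex domains}, Asian J. Math. \textbf{11} (2007).

\bibitem[GP24]{GP24} P.~Graf and A.~Patel, \emph{Uniformization of klt pairs by bounded symmetric domains}, arXiv preprint, October 2024.

\bibitem[GR56]{GR56} H.~Grauert and R.~Remmert, \emph{Plurisubharmonische Funktionen in komplexen R\"aumen}, Math. Z. \textbf{65} (1956).

\bibitem[GKPT20]{GKPT20} D.~Greb, S.~Kebekus, T.~Peternell and B.~Taji, \emph{Harmonic metrics on Higgs sheaves and uniformization of varieties of general type}, Math. Ann. \textbf{378} (2020).

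\bibitem[GuP16]{GuP16} H.~Guenancia and M.~P\u aun, \emph{Conic singularities metrics with prescribed Ricci curvature: general cone angles along normal crossing divisors}, J. Differential Geom. \textbf{103} (2016), arXiv:1307.6375.

\bibitem[Iwa26]{Iwa26} M.~Iwai, \emph{An exposition of Kobayashi's canonical ampleness conjecture}, arXiv:2611.35597.

\bibitem[Keb02]{Keb02} S.~Kebekus, \emph{Characterizing the projective space after Cho, Miyaoka, Mori and Shepherd-Barron}, in: Complex Geometry, Springer, 2002.

\bibitem[KN63]{KN63} S.~Kobayashi and K.~Nomizu, \emph{Foundations of differential geometry}, Vol.~I, Interscience, 1963.

\bibitem[Kre09]{Kre09} A.~Kresch, \emph{On the geometry of Deligne--Mumford stacks}, Proc. Sympos. Pure Math. \textbf{80}, Part~1 (2009).

\bibitem[Lem81]{Lem81} L.~Lempert, \emph{La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule}, Bull. Soc. Math. France \textbf{109} (1981).

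\bibitem[LSWZ26]{LSWZ26} Y.~Li, H.~Sun, Z.~Wang and X.~Zhou, \emph{Disc functionals and rational curves}, arXiv:2611.30833.

\bibitem[MS12]{MS12} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[MY83]{MY83} N.~Mok and S.-T.~Yau, \emph{Completeness of the K\"ahler--Einstein metric on bounded domains and the characterization of domains of holomorphy by curvature conditions}, Proc. Sympos. Pure Math. \textbf{39}, Part~1 (1983).

\bibitem[OAI26]{OAI26} OpenAI, \emph{Canonical ampleness of compact hyperbolic K\"ahler manifolds}, preprint, September 2026, github.com/openai/math.

\bibitem[Pat23]{Pat23} A.~Patel, \emph{Uniformization of complex projective klt varieties by bounded symmetric domains}, arXiv preprint, 2023.

\bibitem[Roy71]{Roy71} H.~L.~Royden, \emph{Remarks on the Kobayashi metric}, Lecture Notes in Math. \textbf{185}, Springer, 1971.

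\bibitem[Sim88]{Sim88} C.~Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. \textbf{1} (1988).

\bibitem[WM57]{WM57} N.~Wiener and P.~Masani, \emph{The prediction theory of multivariate stochastic processes.~I}, Acta Math. \textbf{98} (1957).

\bibitem[Yau78]{Yau78} S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation.~I}, Comm. Pure Appl. Math. \textbf{31} (1978).

\bibitem[Zha26]{Zha26} S.~Zhang, \emph{Remark on Kobayashi's conjecture: a volume Schwarz lemma}, arXiv:2611.26524.

\end{thebibliography}

\end{document}
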